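\documentclass[letterpaper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\LICL}{\mathrm{LICL}}
\newcommand{\wcol}{\mathrm{wcol}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\adw}{\mathrm{adw}}
\newcommand{\subw}{\mathrm{subw}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\E}{\mathbb{E}}

\title{Beyond Linear Time: The Complexity of Subgraph Counting\\ at Every Level of the Bounded Grad Hierarchy}
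\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study counting homomorphisms from a pattern $H$ to an $n$-vertex graph whose depth-$r/2$ minors have bounded density. For $r=0$ these are the graphs of bounded degeneracy. Paul-Pena and Seshadhri showed that, under the Triangle Detection Conjecture, linear time is possible exactly when the longest induced cycle of $H$ has length $\LICL(H)<3(r+2)$. What is the complexity of all the other patterns?

For every $H$ and $r$, we prove that the optimal exponent equals the largest exponent in an explicit finite family of join counting problems. We then bound it by a multicommodity flow parameter $w=w_r(H)$. Homomorphisms can be counted in time $n^{O(w\log 2w)}$ by an algorithm that yields monotone circuits, and every monotone circuit needs size $\Omega(n^{w/4})$. A class of patterns is fixed-parameter tractable if $w$ is bounded, and $\#\mathsf{W}[1]$-hard otherwise. We also show that the exponent is $O((1+\LICL(H)/(r+2))^2)$, however large $H$ is. Our algorithm applies to arbitrary hypergraphs. It shows that bounded submodular width makes exact counting fixed-parameter tractable, which answers an open question on constraint satisfaction with unbounded arity.
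\end{abstract}

\section{Introduction}\label{sec:intro}

Let $H$ be a pattern graph on $k$ vertices and $G$ an input graph on $n$ vertices. We write $\Hom_H(G)$ for the number of edge-preserving maps $V(H)\to V(G)$, and $\Sub_H(G)$ for the number of subgraphs of $G$ isomorphic to $H$. Beginning with Chiba and Nishizeki~\cite{CN85}, much work has asked how sparsity of $G$ helps in computing these numbers.

Sparsity comes in levels. The \emph{grad} $\nabla_{r/2}(G)$ is the largest ratio of edges to vertices in a minor of $G$ at depth $r/2$~\cite{NO12}. Bounding $\nabla_0$ amounts to bounding the degeneracy, and bounding every $\nabla_{r/2}$ gives the classes of bounded expansion. Let $\LICL(H)$ be the length of a longest induced cycle of $H$, or $0$ if there is none. Extending the case $r=0$ of Bera et al.~\cite{BGLSS22}, Paul-Pena and Seshadhri~\cite{PS25a} proved a dichotomy at each level. On inputs of bounded $\nabla_{r/2}$, the number $\Hom_H(G)$ can be computed in linear time if $\LICL(H)<3(r+2)$. Otherwise it cannot, unless the Triangle Detection Conjecture fails.

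This dichotomy treats all superlinear patterns alike. It gives the same lower bound for a cycle of length $3(r+2)$ as for a huge subdivided clique, and no algorithm for either. We ask the following.

\medskip
\emph{For given $H$ and $r$, what is the exponent of computing $\Hom_H(G)$ on inputs of bounded $\nabla_{r/2}$?}

\subsection{Main Result}

Let $\gamma_r(H)$ be the infimum of all $c\ge1$ such that $\Hom_H(G)$ can be computed in time $f(\nabla_{r/2}(G))\,n^c$, for some nondecreasing $f$. We compare it with problems that have no sparsity assumption.

An instance of the \emph{join problem} for a hypergraph $Q=(X,\cE)$ gives a table $T_e$ of assignments to $e$ for each $e\in\cE$. The task is to count the \emph{solutions}: the assignments to $X$ whose restriction to each $e$ lies in $T_e$. The size of the instance is $N=\sum_e|T_e|$. Let $\gamma(Q)$ be the infimum of all $c\geq 1$ for which time $O(N^c)$ suffices. For a graph $F$, this is the exponent of counting colorful copies of $F$ in arbitrary graphs, in terms of the number of edges.

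We also consider \emph{monotone circuits}. These may depend on $G$, and they compute the polynomial
\[
\hom_{H,G}=\sum_{\phi:H\to G}\ \prod_{x\in V(H)}z_{x,\phi(x)}
\]
from its variables and nonnegative constants, using binary additions and multiplications. They model the usual dynamic programs over tree decompositions, after arbitrary preprocessing of $G$.

Section~\ref{sec:defs} defines a finite family $\cQ_r(H)$ of \emph{reach hypergraphs} and a number $w_r(H)\ge1$, the \emph{flow width}. Throughout, $f$ denotes a computable function that may change between occurrences.

\begin{theorem}[Main Theorem]\label{thm:main}
There are absolute constants $c_0,c_1>0$ such that the following holds for every integer $r\ge0$ and every $k$-vertex pattern $H$. Put $w=w_r(H)$.
\begin{enumerate}
\item $\gamma_r(H)=\max_{Q\in\cQ_r(H)}\gamma(Q)$.
\item A deterministic algorithm computes $\Hom_H(G)$, and a monotone circuit for $\hom_{H,G}$, in time $f(k,r,\nabla_{r/2}(G))\cdot n^{c_1w\log_2(2w)}$.
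\item There are infinitely many $G$ with $\nabla_{r/2}(G)<k$ for which every monotone circuit for $\hom_{H,G}$ has size $\Omega_H(n^{w/4})$.
\item $\gamma_r(H)\ge c_0\,\gamma(F)$ for every graph $F$ with at most $w$ edges.
\end{enumerate}
\end{theorem}

No part of the theorem uses a complexity conjecture. It gives a complete classification of pattern classes, which is new already for bounded degeneracy.

\begin{corollary}\label{cor:dichotomy}
Fix $r$ and a recursively enumerable class $\mathcal H$ of patterns. Computing $\Hom_H(G)$ for $H\in\mathcal H$, with parameter $|V(H)|+\lceil\nabla_{r/2}(G)\rceil$, is fixed-parameter tractable if $w_r$ is bounded on $\mathcal H$. Otherwise it is $\#\mathsf{W}[1]$-hard under parameterized Turing reductions.
\end{corollary}

\paragraph{Induced cycles at every exponent.} The ratio $\LICL(H)/(r+2)$ continues to bound the exponent after it passes the threshold $3$.

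\begin{theorem}\label{thm:cycles}
Let $\ell=\lfloor\LICL(H)/(r+2)\rfloor$.
\begin{enumerate}
\item $\gamma_r(H)=O((\ell+1)^2)$ and $w_r(H)=O((\ell+1)^2)$, with absolute implied constants.
\item If $\ell\ge3$, then $\gamma_r(H)\ge\gamma(C_\ell)$, and monotone circuits need size $\Omega_H(n^{3/2})$ on inputs with $\nabla_{r/2}<k$.
\item For every $\ell\ge3$ and $r\geq0$, some $H$ with $\LICL(H)=\ell(r+2)$ has $\gamma_r(H)\ge\gamma(K_\ell)$ and needs monotone circuits of size $\Omega_H(n^{\ell/2})$ on such inputs.
\end{enumerate}
\end{theorem}

\paragraph{Counting with unbounded arity.} Marx~\cite{Mar13} showed that \emph{deciding} a join is fixed-parameter tractable on classes of bounded submodular width $\subw$. Whether the same holds for \emph{counting} has been open; see~\cite{Lan26}. We show that it does. Here $\adw$ denotes adaptive width.

\begin{theorem}\label{thm:joins}
Let $Q$ be a hypergraph and $\alpha=\adw(Q)$. Then $\alpha\le\subw(Q)=O(\alpha\log2\alpha)$, and the join problem for $Q$ can be solved in time $f(Q)\,N^{O(\alpha\log2\alpha)}$. For a recursively enumerable class of hypergraphs, the join problem with parameter $Q$ is fixed-parameter tractable if $\subw$ is bounded, and $\#\mathsf W[1]$-hard otherwise.
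\end{theorem}

\paragraph{What remains open.} The numerical bounds are not fully tight. For monotone circuits, the exponents in Theorem~\ref{thm:main} differ by a factor $O(\log 2w)$. For unrestricted algorithms, our lower bounds are reductions. In Theorem~\ref{thm:cycles}, we do not know whether the quadratic bound can be made linear. We neither use nor reprove the linear-time algorithm of~\cite{PS25a}, which remains the sharp result for $\ell\le2$.

\subsection{Reach Hypergraphs and Flow Width}\label{sec:defs}

Let a graph have a linear order on its vertices. A vertex $z$ is \emph{weakly $(r+1)$-reachable} from $y$ if some $y$--$z$ path with at most $r+1$ edges has $z$ as its smallest vertex. We allow $z=y$.

\begin{definition}
For a linear order $\sigma$ on $V(H)$, write $y\to z$ if $z$ is weakly $(r+1)$-reachable from $y$. Write $a\preceq x$ if a sequence of arrows leads from $x$ to $a$. We call $\preceq$ the \emph{$r$-order generated by $\sigma$}, and put
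\[
R(x)=\{a:a\preceq x\},\qquad U(a)=\{x:a\preceq x\}.
\]
The \emph{reach hypergraph} $Q_\preceq$ has vertex set $V(H)$ and hyperedges $R(x)$ for $x\in V(H)$. The family of all these hypergraphs is $\cQ_r(H)$.
\end{definition}

For $r=0$, the $r$-orders correspond to the acyclic orientations of $H$.

We call the vertices of a hypergraph \emph{variables}, and assume that each lies in a hyperedge. Two variables are adjacent if they share a hyperedge. Paths, components and tree decompositions of a hypergraph refer to this adjacency.

\begin{definition}
A \emph{routing} in $Q=(X,\cE)$ is a random path $P$ whose first and last variables are independent samples from one distribution $\mu$ on $X$. Its \emph{congestion} is $\max_{e\in\cE}\Pr[P\cap e\ne\emptyset]$. The \emph{flow width} $w(Q)$ is the reciprocal of the least congestion of a routing, over all $\mu$. We set $w_r(H)=\max_{Q\in\cQ_r(H)}w(Q)$.
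\end{definition}

The least congestion is attained, by compactness. After shortcutting we may assume that $P$ is always induced, so that it has at most two variables in each hyperedge.

\section{Main Ideas}\label{sec:ideas}

\paragraph{Orders in place of augmented patterns.} Bounded $\nabla_{r/2}$ gives an order on $G$ with small weak reachability sets. Each homomorphism then induces an $r$-order on $H$, and the image of $x$ leaves boundedly many choices for the image of $R(x)$. This turns the problem into joins with tables of linear size. Conversely, the rows of arbitrary tables can serve as the vertices of a graph of bounded $\nabla_{r/2}$. So the translation loses nothing.

\paragraph{The obstacle to counting.} Marx's decision algorithm splits an instance according to statistics of large intermediate tables. The splits add constraints that need not fit in the bags of the final tree decomposition. This is harmless for decision, but it breaks counting. We split only the \emph{input} tables, so every piece is an instance for the same hypergraph. We then know only degrees inside single tables, and the resulting cost function need not be submodular. The main point is that fractional separators can still be rounded at small cost. Along a sweep, we arrange the variables in two laminar families of intervals. A separator then contains every variable on which its members are conditioned.

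\paragraph{Lower bounds.} A routing spreads information so that each hyperedge sees little of it, while every balanced separator sees much of it. This gives the circuit bound. For hardness we also need hyperedges at which entire values can be collected and checked. The dual linear program provides $w$ of them.

\paragraph{Induced cycles.} Without long induced cycles, a minimal bramble has members of small diameter. A fixed point argument turns such a bramble into either a cheap separator, or a random short path that is unlikely to touch any fixed short path. The Gy\'arf\'as path argument excludes the second outcome.

\section{Related Work}\label{sec:related}

For $r=0$, Bressan~\cite{Bre21} bounded the exponent by the DAG-treewidth. Bressan and Roth~\cite{BR21} classified pattern classes for subgraph and induced subgraph counting, and left the homomorphism case open. Gishboliner et al.~\cite{GLSY23} related cycle counting in degenerate graphs to counting shorter cycles in general graphs. Paul-Pena and Seshadhri~\cite{PS25b} reduced further patterns to hypergraph counting, and obtained time $\tilde O(n^{5/3})$ for $k\le9$. Reachability hypergraphs of directed patterns are due to Bressan, Lanzinger and Roth~\cite{BLR23}, and closely related constructions handle functional dependencies~\cite{CK20} and partition constraints~\cite{DMPSS26}. The case $r=0$ of Theorem~\ref{thm:main}(1) is essentially implicit in these works.

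For joins, the closest work is that of Marx~\cite{Mar13}, who also proved $\subw=O(\adw^4)$. From it we take the splitting of tables, the charging of separators to marginals along an order, the recursive construction of the decomposition, and the use of flows for embeddings. Algorithms based on degrees in input tables were studied by Joglekar and R\'e~\cite{JR18}. Bringmann and Gorbachev~\cite{BG26} show that their exponent can exceed $\subw$. Counting in time $\tilde O(N^{\subw})$ remains open. Region growing is due to Leighton and Rao~\cite{LR99}, and was applied to hypergraph widths by Korchemna et al.~\cite{KLSSX24}.

Lanzinger~\cite{Lan26} recently settled the counting question for classes of bounded incidence degeneracy or bounded primal independence number. He also proved $\mathsf W[1]$-hardness for unbounded $\subw$, so the new part of the dichotomy in Theorem~\ref{thm:joins} is the algorithm. As he discusses, refutations of the Exponential Time Hypothesis have been announced. We do not assume it.

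\section{Preliminaries}\label{sec:prelim}

We work in the word RAM model and implement dictionaries by sorting. Let $\wcol_{r+1}(G)$ be the least $c$ such that, in some order, every vertex weakly $(r+1)$-reaches at most $c$ vertices.

\begin{fact}[Zhu~\cite{Zhu09}]\label{fact:zhu}
For each $r\ge0$ there is an explicit polynomial $p_r$ such that every graph $G$ satisfies $\nabla_{r/2}(G)+1\le\wcol_{r+1}(G)\le p_r(\nabla_{r/2}(G))$.
\end{fact}

Let $Q=(X,\cE)$ be a hypergraph. A set function $h$ on $X$ is \emph{admissible} if it is monotone and submodular, $h(\emptyset)=0$, and $h(e)\le1$ for all $e\in\cE$. Its \emph{width} is the minimum, over tree decompositions, of the largest value of $h$ on a bag. Then $\subw(Q)$ is the supremum of these widths, and $\adw(Q)$ is the supremum over additive $h$.

Given a distribution $\mu$ on $X$, a set $Z$ is \emph{$\mu$-balanced} if every component of $X\setminus Z$ has mass at most $1/2$. Every tree decomposition has a $\mu$-balanced bag. A random path with independent $\mu$-distributed ends meets any $\mu$-balanced set with probability at least $1/2$.

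For weights $s:\cE\to\mathbb R_{\ge0}$, let $|s|$ be the total weight, and let $s(Y)$ be the total weight of the hyperedges that meet $Y\subseteq X$. The \emph{length} of a variable is $\lambda_s(a)=\sum_{e\ni a}s(e)$. The length of a path is the sum over all its variables, and $\dist_s(u,v)$ is the least length of a $u$--$v$ path. A path $P$ has length at least $s(P)$, and at most $2s(P)$ if it is induced. A set is \emph{narrow} if $\dist_s(u,v)<1$ for all $u,v$ in it.

\begin{lemma}\label{lem:order}
Let $\preceq$ be an $r$-order on $H$.
\begin{enumerate}
\item[(a)] Every connected set of at most $r+2$ vertices of $H$ has a $\preceq$-least element.
\item[(b)] Every set $U(a)$ is connected in $H$.
\item[(c)] A linear order generates $\preceq$ if and only if it extends $\preceq$. All such orders give the same relation $\to$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\sigma$ generate $\preceq$. For (a), the $\sigma$-smallest vertex of the set is weakly reachable from every other. For (b), if $y\to z$ then the whole witnessing path lies in $U(z)$; concatenate such paths. For (c), clearly $\sigma$ extends $\preceq$. By (a), any other extension has the same smallest vertex as $\sigma$ on every path with at most $r+1$ edges. So it gives the same arrows.
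\end{proof}

\section{The Equivalence with Joins}\label{sec:equiv}

We first compute a good order on $G$. The construction uses the fraternal augmentations of~\cite{NO12,PS25a}. We include a proof because only $\nabla_{r/2}$ may be used.

\begin{lemma}\label{lem:wreach}
In time $f(r,\nabla_{r/2}(G))\,n\log n$ we can compute an order $<$ on $V(G)$ and sets $W(u)$ of size at most $f(r,\nabla_{r/2}(G))$, such that $W(u)$ contains every vertex weakly $(r+1)$-reachable from $u$.
\end{lemma}
\begin{proof}
Here ``bounded'' means bounded in terms of $r$ and $\nabla_{r/2}(G)$. Let $D_1$ be a degeneracy orientation of $G$, with all arcs of weight $1$. For $j=2,\dots,r+1$, join by an edge of weight $j$ all distinct nonadjacent $u,v$ for which $D_{j-1}$ has arcs $yu,yv$ of total weight $j$. Add a degeneracy orientation of these new edges to obtain $D_j$.

By induction, each edge $uv$ of weight $j$ comes with a $u$--$v$ walk of length $j$ in $G$, every vertex of which reaches $u$ or $v$ along at most $j-1$ arcs of $D_{j-1}$. Indeed, we may concatenate the walks of $yu$ and $yv$. Let $z$ be the smallest vertex of this walk in an order attaining $\wcol_{r+1}(G)$, and say that $z$ reaches $u$. Given $v$, there are boundedly many choices for $z$ by Fact~\ref{fact:zhu}. If $D_{j-1}$ has bounded outdegree, there are then boundedly many for $u$. So the new edges have an orientation of bounded outdegree, and hence bounded degeneracy. Thus every $D_j$ has bounded outdegree and can be built in the stated time.

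Let $O(u)$ be the set reached from $u$ along at most $r+1$ arcs of $D_{r+1}$. The graph $G^+$ that joins each $u$ to $O(u)\setminus\{u\}$ has bounded degeneracy. Choose $<$ so that each vertex has boundedly many smaller $G^+$-neighbors. Let $W(u)$ consist of $O(u)$ and the smaller $G^+$-neighbors of its members.

Suppose a path $P$ witnesses that $v$ is weakly reachable from $u$. Ignoring directions, consider the $u$--$v$ paths of $D_{r+1}$ inside $V(P)$ of total weight at most $r+1$. Take one with the fewest arcs. No inner vertex has two outgoing arcs on it, since these could be replaced by one arc of at most their total weight. So some $z\in V(P)$ lies in $O(u)\cap O(v)$. As $v\le z$, we get $v\in W(u)$.
\end{proof}

\begin{lemma}\label{lem:forward}
In time $f(k,r,\nabla_{r/2}(G))\,n\log n$ we can build, for each $r$-order $\preceq$, an instance for $Q_\preceq$ of size $f(k,r,\nabla_{r/2}(G))\,n$. The solution sets of these instances partition the homomorphisms from $H$ to $G$.
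\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:wreach} and number $V(H)$. A homomorphism $\phi$ orders $V(H)$ by comparing the pairs $(\phi(x),x)$ lexicographically. Call the $r$-order so generated the \emph{type} of $\phi$. Let the table of $R(x)$ contain the maps $\psi:R(x)\to V(G)$ such that
\begin{enumerate}
\item[(i)] $\psi$ preserves the edges of $H[R(x)]$;
\item[(ii)] $(\psi(a),a)<(\psi(b),b)$ whenever $a\prec b$ in $R(x)$;
\item[(iii)] $\psi(z)\in W(\psi(y))$ whenever $y\to z$ in $R(x)$.
\end{enumerate}
By (iii), each value of $\psi(x)$ has boundedly many extensions, which we can list.

Every edge of $H$ and every comparable pair lies in some $R(x)$. By Lemma~\ref{lem:order}(c), each solution is therefore a homomorphism of type $\preceq$. Conversely, such a homomorphism $\phi$ satisfies (i) and (ii). It maps a path witnessing $y\to z$ to a walk with smallest vertex $\phi(z)$, which gives (iii).
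\end{proof}

\begin{lemma}\label{lem:backward}
Given an instance for $Q_\preceq$ of size $N$, we can build in time $f(k)N\log N$ an $N$-vertex graph $G$ with $\nabla_{r/2}(G)<k$, and a homomorphism $G\to H$ viewed as a coloring. The color-preserving homomorphisms $H\to G$ correspond bijectively to the solutions.
\end{lemma}
\begin{proof}
The vertices are the pairs $(x,t)$ with $t\in T_{R(x)}$, and $(x,t)$ has color $x$. Join $(x,t)$ and $(y,t')$ if $xy\in E(H)$ and $t,t'$ agree on $R(x)\cap R(y)$. Since $R(x)$ and $R(y)$ are nested, there are at most $kN$ edges.

A color-preserving homomorphism selects one row from each table. The selected rows agree on each variable $a$, because $U(a)$ is connected. So they form a solution, and every solution arises exactly once.

Order $V(G)$ by color, using a linear extension of $\preceq$. Suppose $(z,t')$ is weakly $(r+1)$-reachable from $(x,t)$. The colors on the witnessing path form a connected set of at most $r+2$ vertices, whose least element is $z$. Hence every row on the path assigns all of $R(z)$, and $t'$ is the restriction of $t$. This gives $\wcol_{r+1}(G)\le k$, and Fact~\ref{fact:zhu} applies.
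\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Lemma~\ref{lem:forward} gives one inequality. For the other, take $G$ from Lemma~\ref{lem:backward}. For $J\subseteq V(H)$, let $G_J$ be obtained by deleting the colors in $J$. Then $\sum_J(-1)^{|J|}\Hom_H(G_J)$ counts the homomorphisms that use every color. Composing such a map with the coloring gives an automorphism of $H$. So the sum equals $|\mathrm{Aut}(H)|$ times the number of solutions. Every $G_J$ has $\nabla_{r/2}<k$.
\end{proof}

\section{The Upper Bound}\label{sec:upper}

Fix a hypergraph $Q=(X,\cE)$ with $k$ variables, and put $w=w(Q)$. We prove the following.

\begin{theorem}\label{thm:upper}
The join problem for $Q$ can be solved in time $f(Q)N^{O(w\log2w)}$. In the same time we can build a monotone circuit for the sum, over all solutions, of the product of indeterminate weights of their rows.
\end{theorem}

Together with Lemma~\ref{lem:forward}, this gives Theorem~\ref{thm:main}(2). For the circuit, give the row $\psi$ of $R(x)$ the weight $z_{x,\psi(x)}$.

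\subsection{Regular Tables and the Cost of a Set}

Assume $N\ge2$. Let $T$ be a nonempty table on $e$, let $A\subseteq e$, and let $a\in e\setminus A$. Define $\deg_T(a\mid A)$ as the largest number of values of $a$ that occur in $T$ together with one assignment to $A$. Put $d_e(a\mid A)=\log_N\deg_T(a\mid A)$. This lies in $[0,1]$ and does not increase when $A$ grows. Call $T$ \emph{regular} if, for every sequence of distinct $a_1,\dots,a_j\in e$,
\begin{equation}\label{eq:regular}
\sum_{i=1}^j d_e(a_i\mid\{a_1,\dots,a_{i-1}\})\le2.
\end{equation}

\begin{lemma}\label{lem:split}
Each table can be partitioned into at most $f(k)$ regular tables in time $f(k)N\log N$.
\end{lemma}
\begin{proof}
Write $T[A]$ for the projection to $A$. Along any sequence, the product of the averages $\bar d=|T[A\cup\{a\}]|/|T[A]|$ telescopes to at most $N$. So if $T$ is not regular, some pair $(a,A)$ has $\deg_T(a\mid A)>N^{1/k}\bar d$. Split the rows according to whether their restriction to $A$ occurs with at most $N^{1/(2k)}\bar d$ values of $a$. In the first part $\deg_T(a\mid A)$ falls by a factor of at least $N^{1/(2k)}$. In the second part $|T[A]|$ does.

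There are at most $(k+1)2^k$ degrees and projection sizes. They lie in $[1,N]$ and never grow on passing to a nonempty subtable. So recursive splitting ends at depth at most $2k(k+1)2^k$.
\end{proof}

Choosing one part of each table partitions the solutions among $f(Q)$ instances for the same $Q$. We may therefore assume that all tables are regular, keeping the original value of $N$. For $S\subseteq X$ and a linear order $\pi$ on $S$, define
\[
c_\pi(a)=\min_{e\ni a}d_e\bigl(a\mid\{b\in S\cap e:b<_\pi a\}\bigr),
\qquad
\cost(S)=\min_\pi\sum_{a\in S}c_\pi(a).
\]
A single variable has cost at most $1$.

\begin{lemma}\label{lem:cost}
Let $\pi$ be an order on $S$.
\begin{enumerate}
\item[(a)] Let $S'\subseteq S$ and $Z\subseteq X$. Suppose every $\pi$-earlier neighbor of a member of $S'$ lies in $S'\cup Z$. Then $\cost(Z\cup S')\le\cost(Z)+\sum_{a\in S'}c_\pi(a)$. In particular, cost is subadditive.
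\item[(b)] For any weights $s$, we have $\sum_{a\in S}\lambda_s(a)c_\pi(a)\le2s(S)$. In particular, if $\lambda_s\ge\delta>0$ on $S$, then $\cost(S)\le2|s|/\delta$.
\item[(c)] In time $f(Q)N^{\cost(S)+O(1)}$ we can list at most $N^{\cost(S)}$ assignments to $S$ that include the restriction of every solution.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), list $Z$ in its best order, followed by $S'\setminus Z$ in the order $\pi$. In each hyperedge, a member of $S'\setminus Z$ is now conditioned on a superset of what it was conditioned on before.

For (b), inequality \eqref{eq:regular} gives $\sum_{a\in S\cap e}c_\pi(a)\le2$ for each $e$. Multiply by $s(e)$ and sum over the hyperedges that meet $S$.

For (c), assign the variables in the best order. Take the candidate values for $a$ from the table that attains $c_\pi(a)$. Each partial assignment has at most $N^{c_\pi(a)}$ of them.
\end{proof}

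\subsection{Cheap Balanced Separators}

\begin{lemma}\label{lem:metric}
For every distribution $\mu$ on $X$, there are weights $s$ with $|s|\le5w$ such that every narrow set has mass less than $1/2$.
\end{lemma}
\begin{proof}
Choose $s\geq0$ to maximize the continuous function
\[
\Phi(s)=\E_{u,v\sim\mu}\min\{1,\dist_s(u,v)\}-\frac{|s|}{5w}.
\]
Since $\Phi(0)\ge0$, a maximizer exists and has $|s|\le5w$. Suppose $A$ is narrow and $\mu(A)\ge1/2$. Let $\mu_A$ be $\mu$ conditioned on $A$. Every routing with end distribution $\mu_A$ has congestion at least $1/w$. By the minimax theorem, there are weights $s'$ with $|s'|=w$ and
\[
\E_{u,v\sim\mu_A}\ \min_{P\text{ a $u$--$v$ path}}s'(P)\ge1.
\]
Hence $\E_{u,v\sim\mu_A}\dist_{s'}(u,v)\ge1$. Now $\dist_{s+\varepsilon s'}\ge\dist_s+\varepsilon\,\dist_{s'}$, and $\dist_s<1$ on $A$. For small $\varepsilon>0$ we obtain $\Phi(s+\varepsilon s')-\Phi(s)\ge\varepsilon(1/4-1/5)>0$, a contradiction.
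\end{proof}

The next lemma is the key rounding step. It plays the role of Marx's rounding for submodular functions~\cite{Mar13}, but needs only degrees within single tables. The use of two shifted grids is the standard one-third trick.

\begin{lemma}[Sweep lemma]\label{lem:sweep}
Let $Y\subseteq X$. Give each $a\in Y$ a closed real interval $I(a)$ of length $\lambda_s(a)\in(0,1/3)$, so that adjacent variables have intersecting intervals. Then there are sets $Z_\theta\subseteq Y$, for $\theta\in\mathbb R$, such that $Z_\theta\supseteq\{a:\theta\in I(a)\}$ and
\[
\int\cost(Z_\theta)\,d\theta\le24\,s(Y).
\]
\end{lemma}
\begin{proof}
The first grid consists of the intervals $[i2^{-j},(i+1)2^{-j})$ with $i\in\mathbb Z$ and $j\ge0$. The second is its translate by $1/3$. Within one grid, intersecting intervals are nested. At scale $2^{-j}$, endpoints of different grids are at least $2^{-j}/3$ apart.

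For $a\in Y$, choose $j\geq 0$ with $3\lambda_s(a)<2^{-j}\le6\lambda_s(a)$. Then $I(a)$ avoids the endpoints of one of the grids at this scale. So it lies in an interval $J(a)$ of that grid with $|J(a)|\le6\lambda_s(a)$. This partitions $Y$ into $Y_1,Y_2$ according to the grid used.

Let $\pi_i$ order $Y_i$ by nonincreasing $|J(a)|$, and put $Z^i_\theta=\{a\in Y_i:\theta\in J(a)\}$. If $b$ is an earlier neighbor of $a$ in $Y_i$, then $J(b)$ meets $J(a)$ and hence contains it. So $Z_\theta^i$ contains all earlier neighbors of its members. By Lemma~\ref{lem:cost}(a) and (b),
\[
\int\cost(Z^i_\theta)\,d\theta\le\sum_{a\in Y_i}|J(a)|\,c_{\pi_i}(a)\le12\,s(Y).
\]
Take $Z_\theta=Z^1_\theta\cup Z^2_\theta$ and use subadditivity.
\end{proof}

\begin{lemma}\label{lem:separator}
For every $\mu$, there is a $\mu$-balanced set of cost $O(w\log2w)$.
\end{lemma}
\begin{proof}
Take $s$ from Lemma~\ref{lem:metric}, and increase it slightly so that all weights are positive and $|s|\le6w$. It suffices to find a cheap $Z$ for which all components of $X\setminus Z$ are narrow. Put $L=\log_2(6w)$ and $\delta=1/(30L)$. Start with $Z=\{a:\lambda_s(a)\ge\delta\}$, which has cost at most $2|s|/\delta$, and let $Y=X\setminus Z$.

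While $Y$ has a component that is not narrow, choose $u$ in that component. Let $g(a)$ be the least length of a $u$--$a$ path inside $Y$, and put $B_i=\{a\in Y:g(a)\le2i\delta\}$. Some variable has $1/2\le g(a)<\infty$. A shortest path to it is induced, and has an initial part of length in $(\delta,2\delta]$. Hence $s(B_1)\ge\delta/2$. Since $|s|\le6w$, there is an index
\[
1\le i\le\lceil\log_2(12w/\delta)\rceil\le2L+7\le5L
\qquad\text{with}\qquad s(B_{i+1})\le2s(B_i).
\]
Apply Lemma~\ref{lem:sweep} to $B_{i+1}$ with $I(a)=[g(a)-\lambda_s(a),g(a)]$. Adjacent variables have intersecting intervals, by the triangle inequality. By averaging, some $\theta\in[2i\delta,(2i+1)\delta]$ satisfies
\[
\cost(Z_\theta)\le48\,s(B_i)/\delta.
\]
The set $K=\{a\in Y:g(a)\le\theta\}$ is narrow, because $\theta\le11L\delta<1/2$. Any neighbor $b\in Y\setminus K$ of $K$ has $g(b)-\lambda_s(b)\le\theta<g(b)\le\theta+\delta$. So $b\in B_{i+1}$ and $b\in Z_\theta$. Add $Z_\theta$ to $Z$, and delete $K\cup Z_\theta$ from $Y$.

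No neighbor of $K$ remains in $Y$. In particular, the hyperedges that meet $B_i\subseteq K$ are never charged again. At termination, subadditivity gives $\cost(Z)\le50|s|/\delta=O(w\log2w)$. Every component of $X\setminus Z$ lies in one of the sets $K$ or is a component of the final $Y$, so it is narrow.
\end{proof}

\subsection{The Counting Algorithm}

\begin{lemma}\label{lem:td}
Suppose every $\mu$ has a $\mu$-balanced set of cost at most $\beta$. Then $Q$ has a tree decomposition in which each bag is contained in a set of cost at most $3\beta+3$.
\end{lemma}
\begin{proof}
Write $\partial K$ for the set of neighbors of $K$ outside $K$. We prove the following by induction on $|K|$. If $\cost(S)\le2\beta+2$ and $K$ is a component of $X\setminus S$, then $K\cup\partial K$ has such a decomposition with a bag containing $\partial K$. The case $S=\emptyset$ gives the lemma.

Let $\pi$ be a best order on $S$. Let $\mu$ be proportional to $c_\pi$, or arbitrary if $\cost(S)=0$. Take a $\mu$-balanced set of cost at most $\beta$, and add one variable of $K$. This gives a $\mu$-balanced set $Z$ of cost at most $\beta+1$. The root bag is $(S\cup Z)\cap(K\cup\partial K)$, and $\cost(S\cup Z)\le3\beta+3$.

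Let $K'$ be a component of $K\setminus Z$, and let $C$ be the component of $X\setminus Z$ that contains it. Put $S'=Z\cup(S\cap C)$. All neighbors of $S\cap C$ lie in $C\cup Z$, so Lemma~\ref{lem:cost}(a) gives
\[
\cost(S')\le\beta+1+\tfrac12\cost(S)\le2\beta+2.
\]
Moreover, $K'$ is a component of $X\setminus S'$, it is smaller than $K$, and $\partial K'$ lies in the root bag. Attach to the root the decomposition given by induction, for each $K'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Consider one regular instance. Search over all tree decompositions with at most $k$ bags, and all ordered supersets of their bags, to minimize the largest cost. Costs are compared by multiplying integer degrees. By Lemmas~\ref{lem:separator} and~\ref{lem:td}, the minimum is $O(w\log2w)$.

Use Lemma~\ref{lem:cost}(c) and projection to get a list of candidate assignments for each bag. Assign each hyperedge to one bag containing it, and discard the candidates that violate its table. The solutions correspond bijectively to the choices of one candidate per bag that agree on adjacent bags.

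Count these choices from the leaves upward. The value of a candidate is a product over the children of its bag. The factor for a child is the sum of the values of its compatible candidates. For the weighted version, also multiply by the weights of the rows assigned to the bag. Finally, add the results of all regular instances. Only additions and multiplications are applied to the values.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

\subsection{Monotone Circuits}

\begin{lemma}\label{lem:adw}
For every hypergraph $Q$, we have $w(Q)/4\le\adw(Q)\le\subw(Q)=O(w(Q)\log2w(Q))$.
\end{lemma}
\begin{proof}
Take an optimal routing $P$ by induced paths, and put $\nu(a)=\frac{w(Q)}2\Pr[a\in P]$. Its additive extension is admissible. A balanced bag meets $P$ with probability at least $1/2$, so its weight is at least $w(Q)/4$.

For the last bound, let $h$ be admissible and set $d_e(a\mid A)=h(A\cup\{a\})-h(A)$. These numbers lie in $[0,1]$, are nonincreasing in $A$, and satisfy \eqref{eq:regular}. Lemmas~\ref{lem:cost}(a,b), \ref{lem:sweep}, \ref{lem:separator} and~\ref{lem:td} use nothing else about $d_e$. Submodularity gives $h(S)\le\cost(S)$, and $h$ is monotone. So the width of $h$ is $O(w(Q)\log2w(Q))$.
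\end{proof}

The next lemma, applied to the function $\nu$ above, proves Theorem~\ref{thm:main}(3). Its proof is the parse tree argument of Jerrum and Snir~\cite{JS82}, in the form used for homomorphisms and joins in~\cite{KPR23,FKZ24}.

\begin{lemma}\label{lem:monotone}
Let $\nu$ be an additive admissible function of width $\alpha>0$ on $Q_\preceq\in\cQ_r(H)$. For infinitely many $G$ with $\nabla_{r/2}(G)<k$, monotone circuits for $\hom_{H,G}$ have size $\Omega_H(n^\alpha)$.
\end{lemma}
\begin{proof}
For a large integer $t$, give each variable $a$ a domain of size $\lfloor t^{\nu(a)}\rfloor$, and let every table contain all assignments. Lemma~\ref{lem:backward} gives a graph $G$ with $n\le kt$. In a circuit for $\hom_{H,G}$, set $z_{x,v}=0$ unless $v$ has color $x$. The circuit now has one monomial for each assignment to $V(H)$, namely the product of its $k$ rows.

Each such monomial has a parse tree. It is obtained by following one operand of each addition and both operands of each multiplication, and then suppressing the additions. Its leaves are positive constants and one row for each $x\in V(H)$. Place each variable $a$ in the bags of the smallest subtree spanning the leaves for $U(a)$. This is a tree decomposition of $Q_\preceq$, so some node has a bag of weight at least $\alpha$. Record the gate of this node, and the sets of pattern vertices below its two children, if it has children. There are at most $3^k$ records per gate, and the record determines the bag.

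Two assignments with the same record agree on the bag. At a leaf this is immediate. At a multiplication, each variable of the bag occurs both inside and outside the subtree of some child. Exchange that subtree between the two parse trees. There is no cancellation, so the result is a monomial of the output. Its rows are therefore consistent, which forces the two values of the variable to agree.

Thus a record accounts for at most a $2^kt^{-\alpha}$ fraction of all assignments. The circuit has at least $6^{-k}t^\alpha$ gates.
\end{proof}

\subsection{Simulating Any Graph with Few Edges}

Routing the digits of a value separately is an idea also used in~\cite{Mar13,Lan26}.

\begin{lemma}\label{lem:embed}
Let $F$ be a graph without isolated vertices and with at most $w=w(Q)$ edges. An instance for $F$ of size $N$ can be converted, in time $f(Q)N^{O(1)}$, into an instance for $Q$ with the same number of solutions. The implied constant is absolute.
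\end{lemma}
\begin{proof}
Number the edges of $F$ from $1$ to $t$. Take an optimal routing $P$ by induced paths, with end distribution $\mu$. Take $s$ from Lemma~\ref{lem:metric}.

\emph{Choosing hyperedges.} For each $u$, the set $\{v:\dist_s(u,v)<1/2\}$ is narrow. So with probability at least $1/2$, the path $P$ has length at least $1/2$, and then $s(P)\ge1/4$.

Enlarge the probability space so that it has no atoms. We choose disjoint events $\cA_1,\dots,\cA_t$, each of probability $1/(50w)$, and hyperedges $e_1,\dots,e_t$ such that $P$ meets $e_i$ on $\cA_i$. This can be done greedily. The events already chosen have total probability at most $1/50$. The integral of $s(P)$ over their complement is thus at least $(1/2-1/50)/4>1/10$. As $|s|\le5w$, some hyperedge meets $P$ on a part of the complement of probability at least $1/(50w)$.

\emph{Connecting them.} Define a random walk $\Pi_i$ as follows. Sample $P$ conditioned on $\cA_i$, and follow it from $e_i$ back to its first variable $u$. Then take an independent $z\sim\mu$, and follow a path drawn from the routing conditioned on its ends being $u,z$. Since the events $\cA_i$ are disjoint, the laws of $u$ for $i=1,\dots,t$ sum to at most $50w\mu$. For each hyperedge $e$, each of the two parts of the walks therefore contributes at most $50w\Pr[P\cap e\ne\emptyset]\le50$ to the sum in
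\[
\sum_{i=1}^t\Pr[\Pi_i\cap e\ne\emptyset]\le100.
\]

For each vertex $v$ of $F$, arrange its edges cyclically, and create a \emph{link} labeled $v$ from each to the next. A vertex of degree one gives a loop. Each index $i$ occurs four times as the end of a link. For a link from $i$ to $j$, sample $\Pi_i$ and $\Pi_j$ with the same $z$. Their union is connected and meets both $e_i$ and $e_j$. Each hyperedge meets at most $400$ of these unions in expectation.

By rational approximation, there is an integer $M$ and a list of $M$ such connected sets for each link, so that each hyperedge meets at most $401M$ of all the listed sets. Hyperedges $e_i$ and lists with these properties can be found by exhaustive search, depending only on $Q$ and $F$.

\emph{The instance.} Write the at most $2N$ values in the instance for $F$ with $M$ digits in base $b=\lceil(2N)^{1/M}\rceil$. Each link has $M$ unknown digits, one attached to each set in its list. The value of a variable of $Q$ is the tuple of digits whose sets contain it. The table of $e$ consists of assignments to the digits whose sets meet $e$. It has at most $b^{401M}\le f(Q)N^{401}$ rows.

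The hyperedge $e_i$ sees all digits of the links at $i$. There we require that links with the same label spell the same value, and that the two values form a row for the $i$th edge of $F$. Since the listed sets are connected, a solution gives each digit a single value. The requirements then say exactly that the links encode a solution for $F$.
\end{proof}

\begin{proof}[Proofs of Theorem~\ref{thm:main}(4), Corollary~\ref{cor:dichotomy} and Theorem~\ref{thm:joins}]
Lemma~\ref{lem:embed} gives $\gamma(F)=O(\gamma(Q))$ whenever $F$ has at most $w(Q)$ edges. Together with Theorem~\ref{thm:main}(1), this proves Theorem~\ref{thm:main}(4).

The algorithms and the width inequalities follow from Theorem~\ref{thm:main}(2), Theorem~\ref{thm:upper} and Lemma~\ref{lem:adw}. For hardness, counting $j$-cliques is $\#\mathsf W[1]$-hard~\cite{FG04}, and it reduces directly to the join problem for $K_j$. If the flow width is unbounded on a recursively enumerable class, a dovetailed search finds a member that admits the lists of Lemma~\ref{lem:embed} for $F=K_j$. This gives a parameterized reduction to the join problem. For patterns, follow it by the reduction in the proof of Theorem~\ref{thm:main}(1), whose graphs have $\nabla_{r/2}<|V(H)|$.
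\end{proof}

\section{Induced Cycles and the Exponent}\label{sec:cycles}

Put $\Lambda=(\ell+1)(r+2)$, so that $\LICL(H)<\Lambda$. Two vertex sets of $H$ \emph{touch} if they intersect or are joined by an edge. We write $\Gamma[Z]$ for the closed neighborhood of $Z$. The first lemma is a known consequence of the Gy\'arf\'as path argument.

\begin{lemma}\label{lem:gyarfas}
Let $H'$ be a connected induced subgraph of $H$, with a distribution on its vertices. Then $H'$ has a path $Z$ with at most $\Lambda$ vertices such that every component of $H'-\Gamma[Z]$ has mass at most $1/2$.
\end{lemma}
\begin{proof}
Every connected vertex-weighted graph has an induced path with this separation property~\cite{Gya87,BLMPTV19}. Take a shortest one, $z_1\dots z_j$, and suppose $j>\Lambda$. Then $H'-\Gamma[z_2,\dots,z_j]$ has a component of mass above $1/2$, which must meet $\Gamma[z_1]$. Likewise, $H'-\Gamma[z_1,\dots,z_{j-1}]$ has one that meets $\Gamma[z_j]$. The two components intersect, and their union avoids $\Gamma[z_2,\dots,z_{j-1}]$. A shortest $z_1$--$z_j$ path through this union closes an induced cycle longer than $\Lambda$, a contradiction.
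\end{proof}

\begin{lemma}\label{lem:bramble}
Given finitely many pairwise touching connected sets of $H$, we can choose a nonempty connected subset of each so that the subsets still pairwise touch, and each induces a graph of diameter at most $\Lambda$.
\end{lemma}
\begin{proof}
Choose pairwise touching nonempty connected subsets of least total size. Suppose one of them, $B$, has diameter $D>\Lambda$, attained by $y$ and $y'$. An end of a diameter is not a cut vertex. By minimality, some chosen set $B'$ fails to touch $B\setminus\{y\}$. Thus $B'$ is disjoint from $B$, and $y$ is the only vertex of $B$ with a neighbor in $B'$. Choose $B''$ for $y'$ in the same way. The union $B'\cup B''$ is connected. A shortest $y$--$y'$ path in $B$ and a shortest one through $B'\cup B''$ form an induced cycle longer than $D$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:fixed}
Let $L=9(\ell+1)$ and $Q_\preceq\in\cQ_r(H)$. For every distribution $\mu$ on the variables, there are a $\mu$-balanced set $S$ and weights $s^*$ with $|s^*|\le10L^2$ and $\lambda_{s^*}\ge1$ on $S$.
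\end{lemma}
\begin{proof}
Let $\cC$ be the family of connected sets of $Q_\preceq$ of mass above $1/2$. We need $S$ to meet all of them, so assume $\cC\ne\emptyset$. Adjacent variables $a,b$ have $U(a)\cap U(b)\neq\emptyset$. Hence the sets $\bigcup_{a\in C}U(a)$, for $C\in\cC$, are connected in $H$. They pairwise intersect. Choose subsets $B(C)$ of them by Lemma~\ref{lem:bramble}, and fix a root in each.

For $C,C'\in\cC$, fix a path $P(C,C')$ between the two roots inside $B(C)\cup B(C')$, with at most $2\Lambda+2\le3\Lambda$ vertices. Put $q=\lfloor(r+2)/2\rfloor\ge(r+2)/3$. Cut the path into at most $L$ segments of at most $q$ vertices each. Every segment $I$ has a least vertex $y_I$, by Lemma~\ref{lem:order}(a). Choose $a_I\in C\cup C'$ with $a_I\preceq y_I$.

Let $\xi$ be a distribution on $\cC$, and $\eta$ a distribution on $V(H)$. Let $P=P(C,C')$ for independent $C,C'\sim\xi$, and let $I$ range over the segments of $P$. Give the hyperedge $R(x)$ the weight
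\[
s_x=\E\,\#\{I:y_I=x\}+L\eta(x),
\qquad\text{and put}\qquad
g(x)=\E\,\#\{I:a_I\preceq x\}.
\]
Then $|s|\le2L$. Set $S(\xi,\eta)=\{a:\lambda_s(a)>1/(5L)\}$. If this set meets every member of $\cC$, we are done with $s^*=5Ls$. Suppose that this never happens.

Associate with $(\xi,\eta)$ all pairs $(\xi',\eta')$ such that $\xi'$ is supported on sets disjoint from $S(\xi,\eta)$, and $\eta'$ is supported on the maximizers of $g$. This correspondence has nonempty convex values. Its graph is closed, since the conditions are weak inequalities between continuous functions. Kakutani's theorem gives a fixed point $(\xi,\eta)$. Every variable $a$ of a set in the support of $\xi$ then satisfies $L\eta(U(a))\le\lambda_s(a)\le1/(5L)$. Consequently,
\begin{equation}\label{eq:g}
\max_xg(x)=\sum_x\eta(x)g(x)=\E\sum_I\eta(U(a_I))\le\frac1{5L}.
\end{equation}

Let $H'$ be induced by the sets $B(C)$ for $C$ in the support of $\xi$. It is connected. Apply Lemma~\ref{lem:gyarfas} to the distribution of the root of $B(C)$, with $C\sim\xi$. The resulting path $Z$ touches $P$ with probability at least $1/2$.

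Cut $Z$ into at most $L$ segments of at most $q$ vertices. Fix one of them, and let $z$ be its least vertex. As $z\in V(H')$, some $a\preceq z$ has $\lambda_s(a)\le1/(5L)$. If this segment touches a segment $I$ of $P$, their union is connected and has at most $r+2$ vertices. Its least element is $y_I$ or $z$, which leaves two cases.
\begin{itemize}
\item If $y_I\preceq z$, then $a_I\preceq z$. This happens for some $I$ with probability at most $g(z)$.
\item If $z\preceq y_I$, then $a\in R(y_I)$. This happens for some $I$ with probability at most $\lambda_s(a)$.
\end{itemize}
By \eqref{eq:g} and a union bound, $Z$ touches $P$ with probability at most $L\cdot2/(5L)<1/2$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:subdivision}
Let $F$ have no isolated vertices. Suppose $H$ has an induced subdivision of $F$ in which each edge becomes a path with at least $r+2$ edges. Then for some $r$-order, each set $R(x)\cap V(F)$ is contained in an edge of $F$, and every edge of $F$ occurs as such a set.
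\end{lemma}
\begin{proof}
List first the vertices outside the subdivision, then $V(F)$, and then the inner vertices of each path in their order along the path. The last inner vertex of the path for $ab$ lies in $U(a)\cap U(b)$.

Fix $a\in V(F)$, and let $A$ consist of $a$ and the inner vertices of the paths at $a$. Consider a path with at most $r+1$ edges whose smallest vertex $z$ lies in $A$. It stays in the subdivision. It contains no other vertex of $F$: by its length if $z=a$, and by the order if $z\ne a$. So it stays in $A$. Hence $U(a)\subseteq A$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cycles}]
The set $S$ of Lemma~\ref{lem:fixed} has cost at most $20L^2$, by Lemma~\ref{lem:cost}(b). Using it in place of Lemma~\ref{lem:separator} gives $\gamma_r(H)=O(L^2)$. Now let $P$ be an optimal routing with end distribution $\mu$. Then
\[
\tfrac12\le\Pr[P\cap S\ne\emptyset]\le\E\,s^*(P)\le10L^2/w(Q_\preceq),
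\]
so $w_r(H)\le20L^2$. This proves (1).

In the setting of Lemma~\ref{lem:subdivision}, the join problem for $F$ reduces to that for $Q_\preceq$ with linear size. Fix the variables outside $V(F)$ to a constant. Use the given table when $R(x)\cap V(F)$ is an edge, and otherwise allow all values that occur. Hence $\gamma_r(H)\ge\gamma(F)$. Also, weight $1/2$ on each vertex of $F$ defines an additive admissible function of width at least $(\mathrm{tw}(F)+1)/2$, to which Lemma~\ref{lem:monotone} applies.

For (2), a longest induced cycle of $H$ is such a subdivision of $F=C_\ell$. For (3), take $F=K_\ell$, and let $H$ be obtained by subdividing each edge exactly $r+1$ times.
\end{proof}

\section{From Homomorphisms to Subgraphs}\label{sec:sub}

Let $\mathrm{Spasm}(H)$ be the set of graphs obtained by partitioning $V(H)$ into independent sets and identifying each part to a vertex. The transfer to subgraphs follows~\cite{CDM17,PS25a}.

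\begin{corollary}
The exponent of computing $\Sub_H(G)$ on inputs of bounded $\nabla_{r/2}$ is
\[
\max\{\gamma(Q):H'\in\mathrm{Spasm}(H),\ Q\in\cQ_r(H')\}.
\]
For $w=\max_{H'\in\mathrm{Spasm}(H)}w_r(H')$, it is $O(w\log2w)$, and it is at least $c_0\gamma(F)$ for every graph $F$ with at most $w$ edges.
\end{corollary}
\begin{proof}
By Curticapean, Dell and Marx~\cite{CDM17}, $\Sub_H$ is a linear combination of the functions $\Hom_{H'}$ with $H'\in\mathrm{Spasm}(H)$. Conversely, they show that there are graphs $F_1,\dots,F_j$, depending only on $H$, such that each $\Hom_{H'}(G)$ is a fixed linear combination of the numbers $\Sub_H(G\times F_i)$. Here $\times$ is the categorical product. Ordering by the first coordinate shows $\wcol_{r+1}(G\times F_i)\le|V(F_i)|\,\wcol_{r+1}(G)$. By Fact~\ref{fact:zhu}, these products have bounded $\nabla_{r/2}$. So the exponent is $\max_{H'}\gamma_r(H')$, and Theorem~\ref{thm:main} applies.
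\end{proof}

\end{document}
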